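\documentclass{amsart}
\usepackage{amssymb,amsmath,tikz}

\newcommand{\zed}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fil}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\tilde{s}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Truncating the quantum filtration]{Truncating the quantum filtration of the Khovanov-Rozansky cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every knot $K$ we construct a knot whose quantum filtration is the sum of those of $K$ and the unknot, for all separable potentials of all degrees at once. We extend the slice genus bounds of Wu, Lobb and Lewark--Lobb to a family of concordance homomorphisms indexed by valuations, and deduce that their joint range is closed under taking minima. Hence any distinct members of the family are linearly independent. For each fixed $n\geq3$, the $\mathfrak{sl}(n)$-cohomology maps the concordance group onto the group of all integral piecewise linear functions on $[0,1]$. The new genus bounds are arbitrarily large on knots whose quantum filtration is that of the unknot for every separable potential.
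\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

Let $p(x)\in\C[x]$ be monic of degree $n+1\geq3$, and let $H_p$ be the Khovanov-Rozansky cohomology \cite{KR} with potential $p$. Wu \cite{Wu} proved that the quantum filtration $\fil$ on $H_p$ is a link invariant. Call $p$ \emph{separable} if $p'$ has $n$ distinct roots. For such $p$, Wu and Lobb \cite{Lo1} extended the work of Gornik \cite{Go} and Rasmussen \cite{Ra} to extract slice genus bounds from $\fil$. In particular, $p=x^{n+1}-(n+1)x$ gives an invariant $s_n$ with $|s_n(K)|\leq2(n-1)g_s(K)$, where $g_s$ is the smooth slice genus. Lobb \cite{Lo2} showed that $s_n$ is a concordance homomorphism. Lewark \cite{Le} proved that $s_2,s_3,s_n$ are linearly independent for each $n\geq4$, and conjectured that all the $s_n$ are. Lewark and Lobb \cite{LL1,LL2} found that $\fil$ depends on $p$, and attached a homomorphism $\s_{p,\alpha}$ with $|\s_{p,\alpha}|\leq g_s$ to each simple root $\alpha$ of $p'$. Their family includes $s_n/(2n-2)$.

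What these papers say about the range of the invariants comes from computations for particular knots. We give instead an operation that applies to every knot and has a prescribed effect on the filtration. For separable $p$, a suitably normalized Gornik basis identifies $H_p(K)$ with $\C[x]/(p')$ for every knot $K$ (see Subsection \ref{sub-fil}). So the filtrations of different knots can be added.

\begin{theorem}\label{thm-fil}
For every knot $K$ there is a knot $K^\flat$ such that
\[
\fil^kH_p(K^\flat)=\fil^kH_p(K)+\fil^kH_p(\bigcirc)
\]
for all $k\in\zed$ and all separable potentials $p$ of all degrees.
\end{theorem}

The construction works equivariantly, and so controls a much larger family of genus bounds. Let $P(x)=x^n+a_{n-1}x^{n-1}+\cdots+a_0$ have indeterminate coefficients, and put
\[
A=A_n=\C[a_0,\dots,a_{n-1},X]/(P(X)),\qquad b_j=P^{(j)}(X)/j!,\qquad b=b_1.
\]
Then $A$ is the polynomial ring $\C[X,b_1,\dots,b_{n-1}]$, and $b_n=1$.

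\begin{definition}
Let $\V_n$ be the set of functions $v:A_n\to[0,\infty]$ such that
\[
v(fg)=v(f)+v(g),\qquad v(f+g)\geq\min\{v(f),v(g)\},
\]
$v(0)=\infty$, $v(\C^\ast)=0$ and $v(b)=1$. Let $\V=\bigsqcup_{n\geq2}\V_n$.
\end{definition}

\begin{theorem}\label{thm-genus}
Every $v\in\V$ determines a homomorphism $\s_v$ from the smooth concordance group to $\R$, and
\[
|\s_v(K)|\leq g_s(K).
\]
We have $\s_v(K)=g_s(K)$ for positive knots. Every $\s_{p,\alpha}$ is of the form $\s_v$.
\end{theorem}

Thus the $\s_v$ are slice-torus invariants in the sense of \cite{Le,FLL}. The idea of evaluating valuations on a fractional ideal attached to a knot is taken from the work of Kronheimer and Mrowka \cite{KM} on instanton homology, and Theorem \ref{thm-genus} follows from it by standard arguments. Our main result about the $\s_v$ is the following companion of Theorem \ref{thm-fil}.

\begin{theorem}\label{thm-min}
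For any knots $K_1$ and $K_2$ there is a knot $K$ such that
\[
\s_v(K)=\min\{\s_v(K_1),\s_v(K_2)\}\quad\text{for all }v\in\V.
\]
\end{theorem}

Let $\mathcal{L}$ be the group of functions $v\mapsto\s_v(K)$ on $\V$, where $K$ ranges over all knots. It contains the constant $1$, and by Theorem \ref{thm-min} it is closed under minima and maxima. This leaves no room for relations, or even congruences, among finitely many distinct $\s_v$.

\begin{corollary}\label{cor-indep}
Suppose that $\s_{v_1},\dots,\s_{v_k}$ are pairwise distinct homomorphisms. Then, for any knots $K_1,\dots,K_k$, there is a knot $K$ with $\s_{v_i}(K)=\s_{v_i}(K_i)$ for all $i$. In particular, the set $\{\s_v~|~v\in\V\}$ is linearly independent over $\R$.
\end{corollary}

\begin{proof}
Fix $i$. For each $j\neq i$, some $f\in\mathcal{L}$ has $f(v_i)\neq f(v_j)$. So some integer combination $f_j$ of $f$ and $1$ has $f_j(v_i)>0\geq f_j(v_j)$. The function $h=\max\{0,\min_jf_j\}\in\mathcal{L}$ is positive at $v_i$ and zero at the other $v_j$. If $f\in\mathcal{L}$ and $f(v_i)\geq0$, then, for large $N$, the function $\min\{\max\{f,0\},Nh\}$ agrees with $f$ at $v_i$ and vanishes at the other $v_j$. Sums and differences of such functions give the claim.
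\end{proof}

To use this, one only has to tell the invariants apart, and a single knot goes a long way. Put
\[
\delta(v)=\min\{1,v(b_2)\}.
\]
We show in Proposition \ref{prop-J} that a pretzel knot $J$ has $\s_v(J)=\delta(v)-1$ for all $v\in\V$. For instance $s_n(J)/(2n-2)=-1/(n-1)$, so the independence of the $s_n$ is a special case of Corollary \ref{cor-indep}. But one value of $n$ already yields uncountably many independent bounds. For $n\geq3$ and $\tau\in[0,1]$, let $v_{n,\tau}$ be the monomial valuation that gives $X$, $b_1$ and $b_2,\dots,b_{n-1}$ the weights $0$, $1$ and $\tau,\dots,\tau$. Write $\s_{n,\tau}$ for the corresponding homomorphism. Let $\mathrm{PL}_\zed$ be the group of continuous functions on $[0,1]$ made of finitely many pieces of the form $k\tau+l$ with $k,l\in\zed$.

\begin{theorem}\label{thm-PL}
Fix $n\geq3$. The map $K\mapsto(\tau\mapsto\s_{n,\tau}(K))$ is a split surjection from the smooth concordance group onto $\mathrm{PL}_\zed\cong\zed^\infty$. The invariants $\s_{n,\tau}$, $0\leq\tau\leq1$, are linearly independent.
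\end{theorem}

Piecewise linear concordance homomorphisms were introduced in \cite{OSS}, and Ballinger \cite{Ba} constructed one from Khovanov homology. The earlier $\mathfrak{sl}(n)$ analogue $\gimel_n$ of \cite{LL2} is additive only up to a bounded error. Finally, we compare the new genus bounds with the old ones.

\begin{theorem}\label{thm-compare}
Let $N$ be a positive integer.
\begin{enumerate}
\item There is a knot $K$ such that $H_p(K)\cong H_p(\bigcirc)$ as filtered spaces for every separable $p$ of every degree, and every $\s_{p,\alpha}(K)$ is zero, but $|\s_{n,1/4}(K)|=N$ for all $n\geq3$.
\item There is a knot $K$ with $\s_{n,1/4}(K)=g_s(K)$ for all $n\geq3$, and $|\s_{p,\alpha}(K)|\leq g_s(K)-N$ for all $p$ and $\alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not determine exactly when two of the $\s_v$, or two of the $\s_{p,\alpha}$, coincide. The knot $J$ separates them only by the value of $\delta$. Corollary \ref{cor-indep} says that such coincidences are the only possible relations.
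\end{remark}

Section \ref{sec-KR} reviews the equivariant theory, defines $\s_v$ and proves Theorem \ref{thm-genus}. Section \ref{sec-twist} describes the complexes of two small full twists. In Section \ref{sec-trunc} we build $K^\flat$ from these twists and prove Theorems \ref{thm-fil} and \ref{thm-min}. Section \ref{sec-genus} contains the computation for $J$ and the proofs of Theorems \ref{thm-PL} and \ref{thm-compare}. No computer calculation is used.

\section{The Equivariant Khovanov-Rozansky Cohomology}\label{sec-KR}

\subsection{Complexes of tangles}
Fix $n\geq2$ and let $G=\C[a_0,\dots,a_{n-1}]$, with $\deg x=2$ and $\deg a_i=2(n-i)$. So $\deg b=2n-2$. We write $P[x,y]$ and $P[x,y,w]$ for the first and second divided differences of $P$. Note that $P[X,X]=b$ and $P[X,X,X]=b_2$.

We use Krasner's equivariant version \cite{Kr2} of the construction in \cite{KR}, whose potential has derivative $(n+1)P$, with the conventions of \cite{Wu}. Thus $\Gamma_0$ is a pair of parallel arcs and $\Gamma_1$ is a wide edge. A positive crossing is $\Gamma_1\{n\}\xrightarrow{\chi_1}\Gamma_0\{n-1\}$ in cohomological degrees $-1,0$, and a negative crossing is $\Gamma_0\{1-n\}\xrightarrow{\chi_0}\Gamma_1\{-n\}$ in degrees $0,1$. (The papers \cite{LL1,LL2} use the mirror convention, so their $\s_{p,\alpha}$ has the opposite sign.) We suppress the $\zed_2$-grading, and show quantum shifts only where they matter. We need the following standard facts. For (K1)--(K4) see \cite{KR,Kr2,Wu,LL1}.

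\begin{itemize}
\item[(K1)] An oriented tangle diagram $T$ has a bounded complex $C(T)$ over the homotopy category of graded matrix factorizations. It is compatible with gluing. Up to homotopy equivalence, linear in the variables at the endpoints, it is invariant under Reidemeister moves. A planar graph with two endpoints is isomorphic to a direct sum of shifted arcs.

\item[(K2)] A circle has cohomology $G[x]/(P(x))\{1-n\}$. Saddle maps have degree $n-1$, and saddles in disjoint discs commute up to sign. Up to non-zero scalars, merging with a circle is multiplication, and splitting off a circle is multiplication by $P[x,y]$.

\item[(K3)] If $T$ and $T'$ have the same $2k$ endpoints, the complex $\Hom(C(T),C(T'))$ is the complex of the closed diagram obtained by gluing $T'$ to the reversed reflection of $T$, shifted by $\{k(n-1)\}$.

\item[(K4)] The variable $x$ of a regular edge satisfies $P(x)=0$. The variables of the two edges entering a wide edge satisfy $P[x,y]=0$. Variables on the same component of a tangle act by homotopic maps.

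\item[(K5)] On two oppositely oriented strands, let $\one$ be the identity tangle and $e$ the tangle formed by a cup and a cap. The clasps with two positive and with two negative crossings have complexes homotopy equivalent to
\[
\one\xrightarrow{S}e\xrightarrow{z}\underline{e\{n-1\}}\qquad\text{and}\qquad\underline{e\{1-n\}}\xrightarrow{z}e\xrightarrow{S}\one .
\]
Here $S$ is the saddle, $z$ is the difference of the variables on the two arcs of $e$, and degree $0$ is underlined. This is due to Krasner \cite{Kr1}; see \cite[Section 5]{LL1} for general potentials.

\item[(K6)] On two upward strands let $x,y$ be the bottom variables and $x',y'$ the top ones. Put $F=G[x,y]/(P(x),P[x,y])$. Then $\Hom(\Gamma_0,\Gamma_1)$ and $\Hom(\Gamma_1,\Gamma_0)$ are free $F$-modules on $\chi_0$ and $\chi_1$, and
\begin{gather*}
\Hom(\Gamma_0,\Gamma_0)=G[x,y]/(P(x),P(y)),\qquad\chi_1\chi_0=x-y,\\
\Hom(\Gamma_1,\Gamma_1)=F[x']/((x'-x)(x'-y)),\qquad\chi_0\chi_1=x'-y.
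\end{gather*}
For $k\geq1$, the braid $\sigma_1^{-k}$ has complex homotopy equivalent to
\[
\underline{\Gamma_0\{k(1-n)\}}\xrightarrow{\chi_0}\Gamma_1\xrightarrow{x'-x}\Gamma_1\xrightarrow{x'-y}\Gamma_1\xrightarrow{x'-x}\cdots,
\]
with $k$ copies of $\Gamma_1$. This is the usual consequence of (K3), MOY decompositions I and II, and Gaussian elimination.
\end{itemize}

Link diagrams carry a base point, whose variable is $X$. For such a diagram $D$, let $C(D)$ be the complex obtained by taking the cohomology of the matrix factorizations and shifting by $\{n-1\}$. By (K1), it is a complex of finitely generated free graded $A$-modules, $C(\bigcirc)=A$, and $C(D_1\#D_2)=C(D_1)\otimes_AC(D_2)$. Cobordisms are taken to be products near the base point, so a movie of one induces an $A$-linear chain map.

Closing up (K6), with $x=X$, gives the complex
\begin{equation}\label{torus}
A[y]/(P(y))\twoheadrightarrow F\xrightarrow{0}F\xrightarrow{X-y}F\to\cdots.
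\end{equation}
In particular, the complex of either Hopf link is homotopy equivalent to a free $A$-module lying in even cohomological degrees.

\subsection{The ideal of a knot}
Let $D$ be a knot diagram with writhe $\omega$ and $r$ Seifert circles. Define $\varepsilon=\varepsilon_D:C(D)\to A[b^{-1}]$ on the oriented resolution by
\[
\varepsilon(f(x_1,\dots,x_r))=b^{(\omega-r+1)/2}f(X,\dots,X),
\]
and let it be zero on all other resolutions. It has degree $0$, and it is a chain map because $\chi_1$ lands in the multiples of a difference of variables. The next lemma is a form of the arguments in \cite{Go,Wu,Lo1,LL2}.

\begin{lemma}\label{lem-local}
\begin{enumerate}
\item $\varepsilon_D$ becomes a homotopy equivalence when $b$ is inverted.
\item If $W:C(D_0)\to C(D_1)$ is induced by a connected cobordism of genus $g$ between knots, then $\varepsilon_{D_1}W\simeq\lambda b^g\varepsilon_{D_0}$ for some $\lambda\in\C^\ast$.
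\item Let $U$ be a diagram of the unlink with $m+1-2g$ components, and let $W:C(U)\to C(D)$ be a composition of $m$ saddles. Then, for every commutative $A$-algebra $R$, the map $\varepsilon_DW$ sends $H^0(C(U)\otimes_AR)$ onto $b^gR\subset R[b^{-1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invert $b$. For the variable $x$ of a regular edge, $\eta(x)=P[x,X]/b$ is an idempotent with $(x-X)\eta(x)=0$, and $\eta(X)=1$. By (K4), the complex of a link diagram splits up to homotopy according to the set of components on which $\eta=1$. Call the summand on which $\eta=1$ everywhere monochrome. A resolution with a wide edge contributes nothing to it, since there $b=P[X,X]=0$. The oriented resolution contributes one copy of $A[b^{-1}]$. For a knot there is no other summand, which proves (1).

Reidemeister moves induce isomorphisms of monochrome summands. Circle creations, circle annihilations, merges and splits act on them by $1$, $b^{-1}$, $1$ and $b$, up to non-zero scalars. These maps all commute with the variables of the edges that they leave in place. So the map of a connected cobordism between knots passes only through monochrome summands, and is an equivalence. The homogeneous units of $A[b^{-1}]$ are the elements $\lambda b^k$, and $\deg W=2(n-1)g$. This proves (2).

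For (3), identify $H^0(C(U)\otimes R)$ with the module of the crossingless diagram. By the above, $\varepsilon_DW$ is the substitution $x_i\mapsto X$ followed by multiplication by some $\lambda b^k$. The element $1$ has degree $(1-n)(m-2g)$ and $\deg W=(n-1)m$. Hence $k=g$.
\end{proof}

By (1), any homogeneous $A$-linear chain map $C(D)\to A[b^{-1}]$ is homotopic to a multiple of $\varepsilon$. If it sends some cocycle to a unit, then it is homotopic to $\lambda b^k\varepsilon$, where $\lambda\in\C^\ast$ and $k$ is determined by its degree. We will use this twice to recognize $\varepsilon$.

\begin{definition}
A commutative $A$-algebra $R$ is \emph{admissible} if $b$ is not a zero divisor in $R$. For such an $R$, and a knot $K$ with diagram $D$, put
\[
I(K;R)=\varepsilon\big(H^0(C(D)\otimes_AR)\big)\subset R[b^{-1}].
\]
\end{definition}

By Lemma \ref{lem-local}(2), this $R$-module does not depend on $D$, and a connected cobordism of genus $g$ from $K_0$ to $K_1$ gives
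\begin{equation}\label{genus-ineq}
b^gI(K_0;R)\subset I(K_1;R).
\end{equation}
Let $T_-$ be the negative trefoil. By \eqref{torus}, its complex is equivalent to the sum of $A\cdot P[X,y]$ and a complex that is contractible once $b$ is inverted. Since $\varepsilon(P[X,y])=b^{-1}$, we get
\begin{equation}\label{trefoil}
I(K\#T_-;R)=b^{-1}I(K;R).
\end{equation}

\subsection{The quantum filtration and the invariants $\s_v$}\label{sub-fil}
Given a potential $p$, put $P_t(x)=t^np'(x/t)/(n+1)$, where $\deg t=2$. Sending $P$ to $P_t$ makes
\[
B_p=\C[t,X]/(P_t(X))
\]
a graded $A$-algebra. The complex $C(D)\otimes_AB_p$ is the Rees complex of the filtered complex of \cite{Wu}, shifted by $\{n-1\}$. That is, setting $t=1$ recovers the latter, and its filtration is given by the images of the graded pieces \cite{Kr2,LL1}.

If $p$ is separable, then $B_p$ is admissible and $b$ is invertible in $B_p/(t-1)=\C[X]/(p')$. So $\varepsilon$ induces an isomorphism $H_p(K)\cong\C[X]/(p')$. This is the identification used in Theorem \ref{thm-fil}. Under it,
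\begin{equation}\label{rees}
\fil^{k+1-n}H_p(K)=\{f|_{t=1}~|~f\in I(K;B_p),\ \deg f\leq k\}.
\end{equation}

An element $v\in\V_n$ induces a valuation on the fraction field of $A/v^{-1}(\infty)$. Its valuation ring $R_v$ is an admissible $A$-algebra. Matrices over $R_v$ have Smith normal forms. So, by Lemma \ref{lem-local}(1), $C(D)\otimes R_v$ is the direct sum of one copy of $R_v$ in degree $0$ and of complexes $R_v\to R_v$ with non-zero differential. Hence $I(K;R_v)$ is generated by a single non-zero element.

\begin{definition}
$\s_v(K)$ is the valuation of a generator of $I(K;R_v)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm-genus}]
We have $\varepsilon_{D_1\#D_2}=\varepsilon_{D_1}\otimes\varepsilon_{D_2}$. In the tensor product of the two decompositions above, every summand but $R_v\otimes R_v$ has torsion cohomology, on which $\varepsilon$ vanishes. So $\s_v$ is additive. Applying \eqref{genus-ineq} in both directions gives $|\s_v(K_0)-\s_v(K_1)|\leq g$. This proves concordance invariance and the genus bound. If $D$ is positive, then $C^0(D)$ is the module of the oriented resolution and consists of cocycles. So $I(K;R_v)=b^gR_v$, where $g$ is the genus of the surface given by Seifert's algorithm, and $\s_v(K)=g=g_s(K)$.

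Let $\alpha$ be a simple root of $p'$. Map $A$ to $\C[t]$ by $P\mapsto P_t$ and $X\mapsto\alpha t$, and let $v_{p,\alpha}=\operatorname{ord}_t/(n-1)$. Then $v_{p,\alpha}\in\V_n$, and $C(D)\otimes_A\C[t]$ is the Rees complex of the reduced complex of \cite{LL1}. The free part of its cohomology is generated in degree $2(n-1)\s_{v_{p,\alpha}}(K)$. By definition, this degree is $2(n-1)\s_{p,\alpha}(K)$.
\end{proof}

Under this map $b_2$ goes to a multiple of $t^{n-2}$. Hence
\begin{equation}\label{delta-old}
\delta(v_{p,\alpha})\in\Big\{\frac{n-2}{n-1},\,1\Big\}\subset\{0\}\cup[\tfrac12,1].
\end{equation}

\section{Full Twists on Two and Three Strands}\label{sec-twist}

Consider two or three vertical strands with alternating orientations. Let $e_i$ be the crossingless tangle with a cup and a cap on the strands $i$ and $i+1$, and let $S_i:e_i\to\one$ be the saddle. By (K3), every morphism $e_i\to\one$ is $S_i$ composed with an endomorphism of $e_i$. Let $\Theta$ be the full twist in which oppositely oriented strands cross positively. We write tangles for their complexes and juxtaposition for stacking.

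The first part of the next lemma is in the spirit of Rozansky's description of full twists in Khovanov homology \cite{Ro}. The map $\pi$ is an analogue, for all $n$ but few strands, of the maps behind the adjunction inequalities of \cite{MMSW,Re}.

\begin{lemma}\label{lem-twist}
$\Theta$ is homotopy equivalent to a complex in cohomological degrees $\leq0$ whose term of degree $0$ is a direct sum of shifted copies of the $e_i$. There are a chain map $\pi:\Theta\to\one$ of quantum degree $0$, and chain maps $\iota_i:e_i\to\Theta$, such that $\pi\iota_i=S_i$ for each $i$.
\end{lemma}

\begin{proof}
For two strands this follows from (K5), since $S_1z=0$.

For three strands, $\Theta$ is the product of the positive clasp on the strands $1,2$ and the braid $\Lambda$ in which strand $3$ travels once around the other two. Expand the clasp by (K5), and let $Z=(e_1\xrightarrow{z}e_1)$ be its subcomplex in degrees $-1,0$. The tangle $e_1\Lambda$ is isotopic to $e_1$, so $Z\Lambda\simeq Z$ by (K4). Therefore
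\[
\Theta\simeq\operatorname{Cone}(\Lambda[1]\to Z),
\]
whose terms are those of $Z$ and of $\Lambda[2]$. The braid $\Lambda$ has two positive crossings, between the strands $2$ and $3$, and two negative ones, between the strands $1$ and $3$. So $\Lambda[2]$ lies in degrees $\leq0$. In its term of degree $0$, the positive crossings have their oriented resolutions and the negative ones are wide edges. This graph is $e_2$ with a graph with two endpoints inserted in its through strand. By (K1), it is a sum of shifted copies of $e_2$. This proves the first assertion.

The saddle $S_1$ defines a chain map $Z\to\one$. The obstruction to extending it over the cone lies in $H^{-1}(\Hom(\Lambda,\one))$. By (K3), this is a cohomology group of the closure of $\Lambda^{-1}$, which is a connected sum of two Hopf links. Its cohomology lies in even degrees, so the obstruction vanishes. Let $\pi$ be a homogeneous extension, and let $\iota_1$ be the inclusion of the last term of $Z$.

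It remains to find $\iota_2$. The tangle $\Theta e_i$ is isotopic to $e_i$, and the endomorphisms of $e_i$ of degree $0$ are scalars. So, after fixing equivalences $\Theta e_i\simeq e_i$, the map $\pi e_i:\Theta e_i\to e_i$ is a scalar $\lambda_i$. For a morphism $u:E\to E'$ of crossingless tangles we have, up to sign,
\begin{equation}\label{natural}
u\circ(\pi E)=(\pi E')\circ(\Theta u).
\end{equation}
Taking $u=S_i$ gives $\pi\circ(\Theta S_i)=\pm\lambda_iS_i$. So it suffices to show that $\lambda_2\neq0$. Since $\Theta$ is invertible, $\Theta S_1$ spans the homotopy classes of maps $e_1\to\Theta$ of degree $n-1$. Thus $\iota_1$ is a multiple of it, and $\lambda_1\neq0$. It follows that $\pi e_1e_2$ is an equivalence. Now take for $u$ the saddle $e_1e_2\to e_2$, which is not zero. The left side of \eqref{natural} is then not zero, and so $\lambda_2\neq0$.
\end{proof}

\section{Truncation}\label{sec-trunc}

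A \emph{ribbon presentation of genus $g$} of a knot $K$ is a set of $m\geq1$ disjoint oriented bands on $K$ such that surgery along them yields the unlink with $m+1-2g$ components. It shows that $g_s(K)\leq g$. Every knot has one: cut a Seifert surface of positive genus into a disc. The goal of this section is the following proposition.

\begin{proposition}\label{prop-step}
If $K$ has a ribbon presentation of genus $g$, then there is a knot $K'$, also with a ribbon presentation of genus $g$, such that
\[
I(K';R)=b\,I(K;R)+b^gR
\]
for all $n\geq2$ and all admissible $A_n$-algebras $R$.
\end{proposition}

\subsection{Construction of $K'$}
We first arrange that some arc $\gamma\subset K$ contains exactly one foot of each band. Suppose that $\gamma$ contains one foot of each of $r<m$ bands, and no other feet. Let $L$ be the result of surgery along these $r$ bands. Every component of $L$ meets $\gamma$, because for $r\geq1$ it contains a side of one of these bands. Travel along $L$ from $\gamma$ to a nearest foot of another band, and slide this foot back into $\gamma$. This is an isotopy of the remaining bands on $L$, so it does not change the result of the whole surgery. Now induct on $r$.

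Shrink the bands along their cores. We get a diagram of $K$ containing a box without crossings, in which $\gamma$ runs upward. To the left of $\gamma$, one above another, lie $m$ short arcs of $K$, each entering and leaving through the left side of the box. The bands are the horizontal bands from $\gamma$ to these arcs. Put the base point where $\gamma$ enters the box. Let $c$ be the number of negative crossings of the diagram, and put $\ell=c+1$.

Replace $\gamma$ by a zigzag with three vertical strands, numbered $2,3,4$ from left to right. It goes up along strand $2$, down along strand $3$, and up along strand $4$. The part of the box at the height of the $i$-th short arc is the $i$-th \emph{block}, and in it the short arc is called strand $1$. The orientations of the four strands alternate. Call this diagram $D$.

We mark some discs in $D$, called \emph{sites}. A \emph{round} consists of a site on the strands $1,2,3$ followed by a site on the strands $2,3,4$. Put $\ell$ rounds in each block. Above all blocks, put one more site, the \emph{top site}, on the strands $3,4$. There are $M=2m\ell+1$ sites. See Figure \ref{fig-box}. Insert the twist $\Theta$ at every site, and call the result $D'$. Since $\Theta$ is a pure braid, $D'$ is a diagram of a knot $K'$.

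\begin{figure}[ht]
\begin{tikzpicture}[xscale=.8,yscale=.55]
\draw[dashed] (0,-.8) rectangle (5,8.8);
\draw[->] (2,-1.3)--(2,8) arc (180:0:.5) --(3,0) arc (180:360:.5) --(4,9.3);
\foreach \h in {0,3.3}{
\draw[->,rounded corners] (-.6,3+\h)--(1,3+\h)--(1,.3+\h)--(-.6,.3+\h);
\draw[fill=white] (.7,.7+\h) rectangle (3.3,1.5+\h);
\node at (2,1.1+\h) {\footnotesize$\Theta$};
\draw[fill=white] (1.7,1.8+\h) rectangle (4.3,2.6+\h);
\node at (3,2.2+\h) {\footnotesize$\Theta$};
}
\draw[fill=white] (2.7,6.8) rectangle (4.3,7.6);
\node at (3.5,7.2) {\footnotesize$\Theta$};
\node at (2,-.8) {$\bullet$};
\node at (2.4,-1.25) {\footnotesize$X$};
\end{tikzpicture}
\caption{The box in $D'$, drawn with $m=2$ and $\ell=1$}\label{fig-box}
\end{figure}

From now on $e_1,e_2,e_3$ refer to the numbering of the four strands. Let $D_O$ be the diagram obtained from $D$ by putting $e_1$ or $e_3$, whichever fits, at every site. Let $D_E$ be obtained by putting $e_3$ at the top site and $e_2$ at all other sites.

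The diagram $D_O$ is the result of surgery along the $m$ bands, together with $m(\ell-1)$ circles on the strands $1,2$ and $m\ell+1$ circles on the strands $3,4$. So it represents the unlink with
\begin{equation}\label{count}
(m+1-2g)+(M-m)=M+1-2g
\end{equation}
components. One band next to a site of $D'$ turns $\Theta$ into $\Theta e_i$, which is isotopic to $e_i$. So $M$ bands turn $K'$ into this unlink, and $K'$ has a ribbon presentation of genus $g$.

\subsection{The complex of $K'$}
Fix $n$ and an admissible $R$. In this subsection all complexes are tensored with $R$. Replace $\Theta$ at each site by the complex of Lemma \ref{lem-twist}. This gives a double complex $Y$ whose total complex is homotopy equivalent to $C(D')$. Its \emph{inner} degree comes from the sites and is at most $0$. Its \emph{outer} degree comes from the crossings outside the box and is at most $c$. Applying $\pi$ at every site gives a chain map
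\[
\Pi:Y\to C(D),
\]
which is zero in negative inner degrees.

At each site, write the term of degree $0$ as $O\oplus E$. Here $E$ is the sum of the copies of $e_2$, and $O$ is the sum of the copies of $e_1$ or $e_3$. At the top site, $E=0$. Let $Y_E\subset Y$ be the sum of all terms having the factor $E$ at one or more sites. Let $Y_O\subset Y$ be the sum of the terms having the factor $O$ at every site. Both are subcomplexes, and $Y_O$ is a direct sum of copies of $C(D_O)$.

\begin{lemma}\label{lem-even}
$\Pi(Y_E)\subset b\,C(D)$, and the image of $H^0(Y)$ under $\Pi$ contains $bH^0(C(D))$.
\end{lemma}

\begin{proof}
For a site $\nu$ other than the top one, let $D_\nu$ be the diagram $D$ with $e_2$ at $\nu$ and $e_3$ at the top site. In $D_\nu$ the strands $2,3,4$ again form a single arc without crossings, so $C(D_\nu)\cong C(D)$. The saddle at $\nu$ splits a circle off this arc, and the saddle at the top site merges it back. The arc carries the base point. So, by (K2), the composition $C(D_\nu)\to C(D)$ is a non-zero scalar times $P[X,X]=b$.

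Consider a term of inner degree $0$ with a copy of $e_2$ at $\nu$. It has a copy of $e_3$ at the top site. At both sites $\pi$ factors through the saddle. Applying these two saddles last, we see that $\Pi$ factors on this term through $C(D_\nu)\to C(D)$. This proves the first assertion.

The diagram $D_E$ is $D_\nu$ together with circles between consecutive copies of $e_2$. Create these circles, and then apply the maps $\iota_i$ at all sites. This gives a chain map $C(D_\nu)\to C(D_E)\to Y$. Its composition with $\Pi$ merges the new circles into the arc and then applies the two saddles above. So this composition is a non-zero scalar times $b$.
\end{proof}

\begin{lemma}\label{lem-odd}
$\varepsilon_D\Pi(H^0(Y_O))=b^gR$.
\end{lemma}

\begin{proof}
Let $W:C(D_O)\to C(D)$ be the composition of the $M$ saddles. On each copy of $C(D_O)$ in $Y_O$, the map $\Pi$ is $W$ preceded by a chain endomorphism. So the left side lies in $b^gR$, by \eqref{count} and Lemma \ref{lem-local}(3).

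For the other inclusion, let $i$ be odd and write $\iota_i=\iota_i^O+\iota_i^E$ according to the decomposition $O\oplus E$. The map $\pi\iota_i^E:e_i\to\one$ has degree $n-1$ and factors through copies of $e_2$. By (K3), non-zero maps $e_i\to e_2$ have degree at least $2(n-1)$, and non-zero maps $e_2\to\one$ have degree at least $n-1$. So $\pi\iota_i^E=0$ and $\pi\iota_i^O=S_i$. Thus $W$ factors through $\Pi|_{Y_O}$, and Lemma \ref{lem-local}(3) applies again.
\end{proof}

The next lemma is the reason for using many rounds.

\begin{lemma}\label{lem-key}
The map $H^0(Y_O)\to H^0(Y/Y_E)$ is surjective.
\end{lemma}

\begin{proof}
In $Y/Y_E$, the factor at each site is either $O$ or of negative degree. In particular, the part of inner degree $0$ is $Y_O$. Consider a summand of inner degree $-i$, where $1\leq i\leq c$. At most $i$ of its factors are different from $O$. Since $i<\ell$, every block contains a round in which both factors are $O$.

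Such a round is a sum of copies of $e_1e_3$. So there is a path across the box, starting on the left side between the two ends of the short arc, that passes through this round and misses all four strands. Choose one such path in each block. These paths cut the box into $m+1$ discs, each containing a graph with two endpoints. By (K1), each of these graphs is a sum of arcs. Replacing them by arcs gives exactly the surgery of $K$ along the $m$ bands. Hence our summand, with the outer differential, is a direct sum of complexes of a diagram of an unlink. It therefore has no cohomology in positive outer degrees.

Now let $y$ be a cocycle of total degree $0$ in $Y/Y_E$, and let $-i$ be the lowest inner degree in which it has a non-zero component. This component has outer degree $i$, so $i\leq c$, and it is a cocycle for the outer differential. If $i>0$, it is an outer coboundary by the previous paragraph. Subtracting the corresponding total coboundary from $y$ raises the lowest inner degree. After at most $c$ steps, $y$ lies in $Y_O$.
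\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-step}]
Over $A$, the chain map $\varepsilon_D\Pi$ has degree $0$, and by Lemma \ref{lem-odd} it takes the value $b^g$ on a cocycle. So it is homotopic to a non-zero scalar multiple of $\varepsilon_{D'}$. Hence, for every admissible $R$,
\[
I(K';R)=\varepsilon_D\Pi(H^0(Y)).
\]
This contains $b\,I(K;R)+b^gR$ by Lemmas \ref{lem-even} and \ref{lem-odd}.

Conversely, let $y\in Y$ be a cocycle of degree $0$. By Lemma \ref{lem-key}, after adding a coboundary we have $y=y_O+y_E$, where $y_O$ is a cocycle in $Y_O$ and $y_E\in Y_E$. Then $y_E$ is a cocycle too. By Lemma \ref{lem-even}, $\Pi(y_E)=bu$ for some $u\in C^0(D)$. Since $b$ is not a zero divisor on the free $R$-module $C^1(D)$, $u$ is a cocycle. Thus
\[
\varepsilon_D\Pi(y)=\varepsilon_D\Pi(y_O)+b\,\varepsilon_D(u)\in b^gR+b\,I(K;R).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm-fil} and \ref{thm-min}}
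Choose a ribbon presentation of $K$, of genus $g$ say, and apply Proposition \ref{prop-step} $g$ times. We get a knot $K^{(g)}$ with
\begin{equation}\label{iterate}
g_s(K^{(g)})\leq g\qquad\text{and}\qquad I(K^{(g)};R)=b^gI(K;R)+b^gR.
\end{equation}
Let $K^\flat$ be the connected sum of $K^{(g)}$ and $g$ negative trefoils. By \eqref{trefoil},
\begin{equation}\label{flat}
I(K^\flat;R)=I(K;R)+R
\end{equation}
for all $n$ and all admissible $R$.

\begin{proof}[Proof of Theorem \ref{thm-fil}]
Take $R=B_p$ in \eqref{flat}. All three modules are graded, and $B_p=I(\bigcirc;B_p)$. Now apply \eqref{rees}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-min}]
Taking $R=R_v$ in \eqref{flat} gives $\s_v(K^\flat)=\min\{\s_v(K),0\}$. So the knot $(K_1\#-K_2)^\flat\#K_2$ has the required property.
\end{proof}

\section{Slice Genus and Generalized Rasmussen Invariants}\label{sec-genus}

Let $J$ be the closure of the braid $\sigma_1^{-5}\sigma_2\sigma_1^3\sigma_2$. It is the mirror image of the pretzel knot $P(2,-3,5)$ studied in \cite{Le,LL1}. For the related knot $P(2,-3,7)$ and $3\leq n\leq10$, a complex with entries $P'$ and $P''$ was found by computer in \cite[Section 3]{LL2}. We need the following statement for all $n$.

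\begin{proposition}\label{prop-J}
For every $n\geq2$ and every admissible $R$, we have $I(J;R)=R+b^{-1}b_2R$. In particular, $\s_v(J)=\delta(v)-1$ for all $v\in\V$.
\end{proposition}

\begin{proof}
We use the notation of (K6) with $x=X$, and tensor everything with $R$. Then $F=R[y]/(P[x,y])$ is free over $R$. In $F$ we have $b=(x-y)P[x,x,y]$, so $x-y$ is not a zero divisor in $F$.

\emph{The complex.} Let $N=(N^0\to\cdots\to N^5)$ and $M=(M^0\to\cdots\to M^3)$ be the complexes of $\sigma_1^{-5}$ and $\sigma_1^{-3}$ in (K6). Their differentials are
\[
\partial_0=\chi_0,\qquad\partial_1=\partial_3=x'-x,\qquad\partial_2=\partial_4=x'-y.
\]
Let $T$ be the tangle obtained by closing the third strand of $\sigma_2^{-1}\sigma_1^{-3}\sigma_2^{-1}$. By (K3), $\Hom(T,N)\simeq C(J)\{n-1\}$. The two crossings $\sigma_2^{-1}$ form a negative clasp of oppositely oriented strands in $T$. By (K5), $T$ is equivalent to the total complex of
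\[
M\{1-n\}\xrightarrow{x'-x}M\xrightarrow{S}\hat M.
\]
Here $\hat M$ is $M$ with its right strand closed up, placed next to a vertical strand with variable $y$. Let $w$ be the variable on the closed strand, and put $F_w=R[w]/(P[x,w])$. By MOY decomposition I, $\hat M$ is the tensor product of $\Gamma_0$ with
\[
R[w]/(P(w))\twoheadrightarrow F_w\xrightarrow{0}F_w\xrightarrow{x-w}F_w.
\]
Denote its differentials by $\hat\partial_i$. After rescaling, the saddle $S^0:M^0\to\hat M^0$ is multiplication by $P[y,w]$. Note that
\begin{equation}\label{divided}
P[y,w]=P[x,w]+(y-x)P[x,y,w].
\end{equation}
The maps $S^1,S^2,S^3$ are all the same saddle on $\Gamma_1$. By (K6) it is determined by $S^1\chi_0=\hat\partial_0S^0$, and \eqref{divided} gives $S^i=-P[x,y,w]\chi_1$ for $i=1,2,3$.

A cocycle of degree $0$ in $\Hom(T,N)$ consists of maps $f_i:M^i\to N^i$, $g_i:M^i\to N^{i+1}$ and $h_i:\hat M^i\to N^{i+2}$ for $0\leq i\leq3$, such that
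\begin{align*}
\partial_if_i&=f_{i+1}\partial_i+g_i(x'-x),\tag{a$_i$}\\
\partial_{i+1}g_i&=-g_{i+1}\partial_i+h_iS^i,\tag{b$_i$}\\
\partial_{i+2}h_i&=h_{i+1}\hat\partial_i,\tag{c$_i$}
\end{align*}
where undefined terms are zero. We write $h_i=\tilde h_i\chi_0$, where $\tilde h_i$ is an $R$-linear map from $R[w]/(P(w))$ or $F_w$ to $F$, which we extend linearly in $y$.

The rule $(f,g,h)\mapsto f_0|_{y=x}\in R$ vanishes on coboundaries, because $\chi_1\chi_0=x-y$, and $x'-x$ is zero on $\Gamma_0$. We claim that its image is the ideal $\mathfrak a=bR+b_2R$.

\emph{The image contains $\mathfrak a$.} One cocycle has $f_0=P[x,y]$ and all other components zero. It gives $b$. For another, let $\tilde h_2$ and $\tilde h_3$ be the substitution $w\mapsto y$, let
\[
f_0=f_1=f_2=f_3=g_3=-P[x,y,y],
\]
and let the other components be zero. Then $h_2S^2=h_3S^3=-P[x,y,y](x'-y)$, and all the equations hold. This cocycle gives $-b_2$.

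\emph{The image lies in $\mathfrak a$.} Setting $x'=y=x$ defines ring maps from $F$ and from $\Hom(\Gamma_1,\Gamma_1)$ to $R/\mathfrak a$. Write $\phi\equiv0$ if $\phi$ lies in the kernel. If $\phi\in\Hom(\Gamma_1,\Gamma_1)$ is annihilated by $x'-x$ or by $x'-y$, then it is a multiple of the other one, and so $\phi\equiv0$. Now take any cocycle.
\begin{itemize}
\item By (c$_2$), $\tilde h_3((x-w)u)=(x-y)\tilde h_2(u)\equiv0$ for all $u$. Hence $\tilde h_3(P[x,y,w])\equiv b_2\tilde h_3(1)\equiv0$. So $g_3\equiv0$ by (b$_3$), and $f_3\equiv0$ by (a$_3$).
\item Put $x'=x$ in (a$_2$) and cancel $x-y$. This gives $f_2\equiv f_3\equiv0$.
\item By (c$_0$), $(x-y)\tilde h_0(P[x,w])=0$, so $\tilde h_0(P[x,w])=0$. By \eqref{divided}, $\tilde h_0(P[y,w])\equiv0$. Since $g_0$ is a multiple of $\chi_0$, we have $\partial_1g_0=0$. So (b$_0$) gives $g_1\equiv0$.
\item Now (a$_1$) gives $f_1\equiv f_2+g_1\equiv0$, and (a$_0$) gives $f_0|_{y=x}\in\mathfrak a$.
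\end{itemize}
This proves the claim.

Finally, over $A$ our functional is homogeneous and takes the value $b$, so it is homotopic to some $\lambda b^k\varepsilon$. The identity map from $T^0=\Gamma_0\{4(1-n)\}$ to $N^0=\Gamma_0\{5(1-n)\}$ has degree $1-n$ in $\Hom(T,N)$, and hence degree $2-2n$ in $C(J)$. So $k=1$, and $I(J;R)=b^{-1}\mathfrak a$.
\end{proof}

Thus $\mathcal{L}$ contains $1$ and $\delta$, and with them every function built from these two by sums, differences, minima and maxima.

\begin{proof}[Proof of Theorem \ref{thm-PL}]
We first check that $\tau\mapsto\s_{n,\tau}(K)$ lies in $\mathrm{PL}_\zed$. Let $d$ be the matrix over $A$ of the differential $C^0(D)\to C^1(D)$, and let $r$ be its rank. Let $d^+$ be $d$ with the extra row $\varepsilon$. The valuation $v=v_{n,\tau}$ is finite on $A\setminus\{0\}$, so $d$ has rank $r$ over $R_v$. Putting $d$ in Smith normal form over $R_v$ shows that
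\[
\s_v(K)=\min v\big((r+1)\text{-minors of }d^+\big)-\min v\big(r\text{-minors of }d\big).
\]
The minors do not depend on $\tau$, and the valuation of a non-zero one is the minimum of finitely many functions $k\tau+l$ with $k,l\in\zed$. So the function lies in $\mathrm{PL}_\zed$.

At a corner of a function in $\mathrm{PL}_\zed$, the two adjacent pieces differ by an integral linear function that vanishes there. So the corner is a rational number $l/k$, written in lowest terms, and the difference is an integer multiple of $k\tau-l$. Hence $\mathrm{PL}_\zed$ is the free abelian group with basis
\[
1,\qquad\tau,\qquad\max\{0,k\tau-l\}\quad(0<l<k,\ \gcd(k,l)=1).
\]
Since $\delta(v_{n,\tau})=\tau$, each basis element is the restriction of a function in $\mathcal{L}$. So our homomorphism is onto, and it splits because $\mathrm{PL}_\zed$ is free. The $\s_{n,\tau}$ take distinct values on $J$, so they are linearly independent by Corollary \ref{cor-indep}.
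\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-compare}]
The function $h=|4\delta-1|$ belongs to $\mathcal{L}$. It vanishes at every $v_{n,1/4}$, and by \eqref{delta-old} it is at least $1$ at every $v_{p,\alpha}$.

(1) Choose a knot $K_0$ with $\s_v(K_0)=(N+1)h(v)-N$ for all $v$, and let $K=K_0^\flat$. Then $\s_{p,\alpha}(K_0)\geq1$, so $\s_{p,\alpha}(K)=0$, while $\s_{n,1/4}(K)=-N$.

Let $p$ be separable. The substitutions $X\mapsto\alpha t$, one for each root $\alpha$ of $p'$, embed $B_p$ in $\prod_\alpha\C[t]$ and identify $B_p[b^{-1}]$ with $\prod_\alpha\C[t,t^{-1}]$. By Lagrange interpolation, $B_p$ contains $\prod_\alpha t^{n-1}\C[t]$. Since $\s_{p,\alpha}(K_0)\geq1$ for every $\alpha$, this product contains $I(K_0;B_p)$. So $I(K;B_p)=B_p$ by \eqref{flat}. By \eqref{rees}, $H_p(K)$ has the filtration of the unknot.

(2) Choose $K_0$ with $\s_v(K_0)=-Nh(v)$ for all $v$, and a ribbon presentation of $K_0$ of some genus $g$. Then $Nh\leq g$ by Theorem \ref{thm-genus}. Let $K=K_0^{(g)}$. By \eqref{iterate}, $g_s(K)\leq g$ and $\s_v(K)=g-Nh(v)$. Taking $v=v_{n,1/4}$ shows that $\s_{n,1/4}(K)=g=g_s(K)$. Taking $v=v_{p,\alpha}$ shows that $0\leq\s_{p,\alpha}(K)\leq g-N$.
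\end{proof}

\end{document}
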